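\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[The sharp threshold for uniqueness by noise]{On the sharp threshold for uniqueness by noise in Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
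A Hamilton-Jacobi equation may have several solutions if its Hamiltonian $H(t,x,p)$ violates the Lipschitz-type condition in $x$. We determine how much of this condition is needed when the state is perturbed by a fractional Brownian motion of Hurst index $h$. For Hamiltonians that are Lipschitz in $p$, the critical H\"older exponent in $x$ is $\frac32-\frac1{2h}$. Above it the comparison principle holds almost surely in every dimension, under an additional structural assumption if $h\geq\frac12$. In particular, for $h<\frac13$ continuity in $x$ is enough, and in the convex case the value function is the unique lower semicontinuous solution. Below the critical exponent we construct, in high dimension, a Hamiltonian with two solutions that differ on an open set. For Brownian motion the threshold is therefore $\frac12$, while in the linear theory it is $0$.
\end{abstract}

\maketitle

\section{Introduction}

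\noindent We study the Cauchy problem
\begin{equation}\label{HJ}
\begin{array}{rll}
-U_t+H(t,x,-U_x)=0&\text{in}&]0,T[\,\times\R^n,\\
U(T,x)=g(x)&\text{in}&\R^n.
\end{array}\tag{HJ}
\end{equation}
When $H$ is convex in $p$, this is a Hamilton-Jacobi-Bellman equation, and the expected solution is the value function
\begin{equation}\label{value}
V(t_0,x_0)=\inf\Big\{g(x(T))+\int_{t_0}^TL(t,x(t),\dot x(t))\,dt\Big\}.
\end{equation}
Here $L(t,x,v)=\sup_p\{\langle v,p\rangle-H(t,x,p)\}$, and the infimum runs over absolutely continuous arcs with $x(t_0)=x_0$. Convexity is assumed only where we say so. Subgradients and supergradients are understood in the Fr\'echet sense, relative to $[0,T]\times\R^n$.

\begin{Def}
A lower semicontinuous (lsc) function $W:[0,T]\times\R^n\to\R\cup\{+\infty\}$ is a \emph{supersolution} if
\begin{equation}\label{super}
-p_t+H(t,x,-p_x)\geq0
\end{equation}
for all its subgradients $(p_t,p_x)$ at points with $0\leq t<T$. An upper semicontinuous function with values in $\R\cup\{-\infty\}$ is a \emph{subsolution} if the reverse inequality holds for its supergradients at such points. A locally bounded $U$ is a \emph{solution} of \eqref{HJ} if its upper envelope $U^*$ is a subsolution, its lower envelope $U_*$ is a supersolution, and both equal $g$ at $t=T$. For convex $H$, a \emph{lower semicontinuous solution} \cite{BJ,F} is a supersolution that equals $g$ at $t=T$ and whose subgradients also satisfy the reverse of \eqref{super} for $0<t\leq T$.
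\end{Def}

The uniqueness theorems of Crandall-Lions \cite{CL}, Ishii \cite{I}, Barron-Jensen \cite{BJ}, Frankowska \cite{F} and Galbraith \cite{G} rest on Lipschitz-type conditions modelled on
\begin{equation}\label{SLC}
|H(t,x,p)-H(t,y,p)|\leq C_r(1+|p|)|x-y|\quad\text{for }|x|,|y|\leq r.\tag{SLC}
\end{equation}
Such a condition cannot simply be dropped. Uniqueness fails for a transport equation with continuous velocity \cite{CL}. Misztela \cite{M} found two lsc solutions even for a convex, locally Lipschitz Hamiltonian of linear growth, and asked which further conditions on $H$ give uniqueness.

We answer this question for equations with transport noise. For a continuous path $B:[0,T]\to\R^n$ put
\[
H^B(t,x,p)=H(t,x+B_t,p).
\]
If $U$ solves \eqref{HJ} with the Hamiltonian $H^B$, then $u(t,x)=U(t,x-B_t)$ is the pathwise solution of $-du+H(t,x,-u_x)\,dt-u_x\circ dB=0$. In the language of control, $B$ is added to the state. We show that if $B$ is a fractional Brownian motion (fBm) of Hurst index $h$, then $|x-y|$ in \eqref{SLC} can be replaced by $|x-y|^\gamma$ for $\gamma$ above
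\[
\gamma_h=\frac32-\frac1{2h},
\]
and cannot be so replaced for $\gamma$ below $\gamma_h$. The precise statements are Theorems \ref{thm-pos} and \ref{thm-neg}. Since $\gamma_h<0$ for $h<1/3$, an arbitrarily small noise of this kind restores uniqueness for every Hamiltonian satisfying the basic assumptions (H1)--(H3) of \cite{M}, including the counterexample given there.

The linear case $H=\langle b(t,x),p\rangle$ is well understood. Davie \cite{D} proved that $dx=b\,dt+dB$ has a unique solution for almost every Brownian path if $b$ is bounded. Flandoli-Gubinelli-Priola \cite{FGP} proved well-posedness of the stochastic transport equation for drifts of any positive H\"older exponent, under an integrability condition on the divergence. They singled out nonlinear equations as the major next step. For fBm the threshold for the ordinary equation is $1-\frac1{2h}$. See Catellier-Gubinelli \cite{CG} and Galeati-Gubinelli \cite{GG} for uniqueness, and Hess-Childs and Rowan \cite{HR} for sharpness. The exponent $\gamma_h$ appears in \cite{CG} as a sufficient condition for a Lipschitz flow.

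Less is known for nonlinear first order equations. Gess-Maurelli \cite{GM} obtained uniqueness by noise for scalar conservation laws whose velocity has a weak derivative in $x$. Gassiat-Gess \cite{GaGe} proved bounds on second derivatives for Hamilton-Jacobi equations with the nonlinear noise $|u_x|^2\circ dB$. Their equations are well posed without noise as well.

The loss of half a derivative has a simple explanation. Consider a velocity of wavelength $\delta$ and amplitude $\delta^\gamma$. In time $\delta$ the noise averages it to a deformation with gradient of order $\delta^{\gamma-1/2+1/(2h)}$. For a linear equation the $1/\delta$ successive deformations have random signs, and their sum is of order $\delta^{\gamma-1+1/(2h)}$. A characteristic of a nonlinear equation can cross a whole wavelength in time $\delta$, and so it may choose the sign at every step. The sum is then of order $\delta^{\gamma-\gamma_h}$. We prove that nothing worse can happen, and that this does happen.

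Several tools are borrowed. The positive result combines the averaged fields and nonlinear Young estimates of \cite{CG,GG} with a probabilistic form of Evans' adjoint method \cite{E}. Lemma \ref{lem-av} is a known type of estimate, see \cite{CG,GG,Le}. In the example we choose the velocity at random and use only the H\"older continuity of the noise, an idea found in \cite{HR}. Lemma \ref{lem-iso} is a continuous version of the isolation lemma \cite{MVV}.

Three limitations should be stated. We do not treat $\gamma=\gamma_h$. The dimension of our example is large and grows as $\gamma\nearrow\gamma_h$. Finally, its Hamiltonian is not convex, so we do not claim that $\gamma_h$ is optimal in a fixed dimension or within the convex class.

\section{Existence and uniqueness theorem}

\noindent We use the following assumptions, in which $\gamma,\kappa\in[0,1]$.
\begin{enumerate}
\item[(A1)] $H:[0,T]\times\R^n\times\R^n\to\R$ is continuous.
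\item[(A2)] $|H(t,x,p)-H(t,x,q)|\leq C_0(1+|x|)|p-q|$.
\item[(A3)] $|H(t,x,p)-H(t,y,p)|\leq C_r(1+|p|)|x-y|^\gamma$ for every $r$ and $|x|,|y|\leq r$.
\item[(A4)] $|H(t,x,p)-H(t,x,q)-H(t,y,p)+H(t,y,q)|\leq C_r|p-q||x-y|^\kappa$ for every $r$ and $|x|,|y|\leq r$.
\end{enumerate}
For $\gamma=\kappa=0$ the last two follow from the first two. A convex Hamiltonian with $H\leq C_0(1+|x|)|p|$, as in \cite{M}, satisfies (A2). By an fBm in $\R^n$ we mean any nonzero multiple of the standard one.

\begin{Th}\label{thm-pos}
Let $B$ be an fBm of index $h\in\,]0,1[$, and let $H$ satisfy \textup{(A1)--(A3)} with $\gamma>\gamma_h$. Assume one of the following:
\begin{enumerate}
\item[(a)] $h<1/2$;
\item[(b)] $h=1/2$ and $H$ is convex or concave in $p$;
\item[(c)] \textup{(A4)} holds with $\kappa>1-\frac1{2h}$.
\end{enumerate}
Then for almost every path of $B$ the equation \eqref{HJ} with the Hamiltonian $H^B$ has the following properties.
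\begin{enumerate}
\item[(i)] If $U$ is a subsolution, $W$ is a supersolution and $U(T,\cdot)\leq W(T,\cdot)$, then $U\leq W$.
\item[(ii)] For every continuous $g$ there is exactly one solution. It is continuous, and it is locally Lipschitz if $g$ is.
\item[(iii)] If the Hamiltonian is convex in $p$, then for every lsc $g:\R^n\to\R\cup\{+\infty\}$ the value function is the unique lsc solution.
\end{enumerate}
\end{Th}

The exceptional set of paths does not depend on $g$, and no growth condition is imposed on solutions.

\begin{Th}\label{thm-neg}
Let $h\in\,]1/3,1]$ and $0<\gamma<\gamma_h$. There is a dimension $n$ with the following property. Let $\varepsilon>0$, and let $B$ be any random path in $\R^n$ that is almost surely H\"older continuous of every order less than $h$. Then there are a bounded Lipschitz function $g$ and a Hamiltonian
\begin{equation}\label{form}
H(t,x,p)=\langle b(t,x),p\rangle+H_0(t,p),
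\end{equation}
both deterministic, such that:
\begin{enumerate}
\item[(i)] $b$ is continuous, bounded, divergence free and $\gamma$-H\"older in $x$ uniformly in $t$;
\item[(ii)] $H_0$ is continuous, and it is positively homogeneous and uniformly Lipschitz in $p$;
\item[(iii)] with probability at least $1-\varepsilon$, the problem \eqref{HJ} with $H^B$ has no continuous solution, and has two bounded solutions that differ on a nonempty open set.
\end{enumerate}
\end{Th}

A Hamiltonian of the form \eqref{form} satisfies (A4) with $\kappa=\gamma$. For this class, therefore, the two theorems match for every $h$. For $h<1/2$ they match in the whole class (A1)--(A3).

Theorem \ref{thm-pos} comes from a deterministic result, in which regularity in $x$ is required only of time integrals of $H$. Consider exponents $\alpha,\beta,\mu,\theta\in\,]0,1]$ with
\begin{equation}\label{exp}
\alpha>1/2,\qquad\alpha+\beta>1,\qquad\mu+\theta/2>1.
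\end{equation}
If $H$ is convex or concave in $p$, the last inequality may be weakened to $\mu+\theta\alpha>1$. Put $\sigma=\min\{\alpha,\mu\}$. We say that $H$ satisfies the \emph{averaged Lipschitz-type condition} if
\[
G_{s,t}(x,p)=D_x\int_s^tH(\tau,x,p)\,d\tau
\]
exists and, for some such exponents and every $r$, there is $K$ such that
\begin{equation}\label{ALC}
\begin{aligned}
|G_{s,t}(x,p)|&\leq K_RR\,(t-s)^\alpha,\\
|G_{s,t}(x,p)-G_{s,t}(y,q)|&\leq K_RR\Big[(t-s)^\alpha|x-y|^\beta+(t-s)^\mu\Big|\frac{p-q}R\Big|^\theta\Big]
\end{aligned}\tag{ALC}
\end{equation}
for all $s<t$, $|x|,|y|\leq r$, $R\geq2$ and $|p|,|q|\leq R$, where $K_R=K(\log R)^\sigma$.

\begin{Th}\label{thm-det}
If $H$ satisfies \textup{(A1)}, \textup{(A2)} and \eqref{ALC}, then \eqref{HJ} has the properties \textup{(i)--(iii)} of Theorem \ref{thm-pos}.
\end{Th}

\begin{Prop}\label{prop-av}
Under the assumptions of Theorem \ref{thm-pos}, $H^B$ satisfies \eqref{ALC} almost surely.
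\end{Prop}

Since $H^B$ inherits (A1), (A2) and convexity or concavity, these two results give Theorem \ref{thm-pos}. They are proved in Sections \ref{sec-lip}--\ref{sec-av}. Theorem \ref{thm-neg} is proved in Sections \ref{sec-ex} and \ref{sec-non}.

We freely use the stability of sub- and supersolutions, and the following standard fact \cite{BC}.
\begin{enumerate}
\item[(E)] If $W$ is a supersolution for $t>t_0$, and its values at $t=t_0$ are its lower limits from $t>t_0$, then \eqref{super} holds at $t=t_0$ too. The same is true of subsolutions and upper limits.
\end{enumerate}

\section{Lipschitz solutions}\label{sec-lip}

\noindent In this section we construct Lipschitz solutions under \eqref{ALC}. For a random process $Z$ on $[t_0,t_1]$ and $\nu\geq1$ put
\[
[Z]_\nu=\sup_{j\geq0}\Big(\sum_{[s,t]\in\mathcal D_j}\|Z_t-Z_s\|_2^\nu\Big)^{1/\nu},
\]
where $\mathcal D_j$ is the partition into $2^j$ equal intervals and $\|\cdot\|_m$ is the norm of $L^m(\Omega)$.

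\begin{Lem}\label{lem-sew}
Let $H$ be smooth and satisfy \eqref{ALC} for all $x,y\in\R^n$. Suppose that $\nu\alpha\geq1$, $\mu+\theta/\nu>1$ and $\ell=t_1-t_0\leq1$. Let $Y,P$ be continuous processes such that $|Y_{t_0}|$ is bounded, $\Lip Y\leq C_1$ and $|P|\leq R$. Then $I_t=\int_{t_0}^tH_x(s,Y_s,P_s)\,ds$ satisfies
\[
[I]_\nu\leq C_2K_R\,\ell^\sigma\,(R+[P]_\nu),
\]
where $C_2$ depends only on $C_1$ and the exponents.
\end{Lem}

\begin{proof}
For $J\in\mathcal D_j$ and $k\geq j$, let $S^k_J$ be the sum of $G_{s,t}(Y_s,P_s)$ over the intervals $[s,t]\in\mathcal D_k$ contained in $J$. As $k\to\infty$, it converges in $L^2$ to the increment of $I$ over $J$. Since $\nu\alpha\geq1$,
\[
\Big(\sum_J\|S_J^j\|_2^\nu\Big)^{1/\nu}\leq2^{j/\nu}K_RR\,(\ell2^{-j})^\alpha\leq K_RR\,\ell^\alpha.
\]
Let $u$ denote the midpoint of $[s,t]$. By \eqref{ALC} and H\"older's inequality,
\begin{align*}
\sum_J\|S_J^{k+1}-S_J^k\|_2&\leq\sum_{[s,t]\in\mathcal D_k}\|G_{u,t}(Y_u,P_u)-G_{u,t}(Y_s,P_s)\|_2\\
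&\leq K_RR\Big[C_1^\beta\,2^k(\ell2^{-k})^{\alpha+\beta}+(\ell2^{-k})^\mu\,2^{k(1-\theta/\nu)}\big([P]_\nu/R\big)^\theta\Big].
\end{align*}
Both terms are summable in $k$. It remains to use $x^\theta\leq1+x$.
\end{proof}

\begin{Prop}\label{prop-lip}
Let $H$ satisfy \textup{(A1)}, \textup{(A2)} and \eqref{ALC}, and vanish for large $|x|$. If $g$ is bounded and Lipschitz, then \eqref{HJ} has a Lipschitz solution.
\end{Prop}

\begin{proof}
Extend $H$ to an even $2T$-periodic function of $t$ and mollify it in all variables. Mollify $g$ as well. This preserves convexity and concavity. Up to constant factors, it also preserves the Lipschitz constant in $p$ and \eqref{ALC}, which holds for all $x,y$. Let $C_1-1$ be a uniform bound for $|H_p|$.

By the Arzel\`a-Ascoli theorem and stability, it suffices to bound $|U_x|$ for the smooth problems independently of the mollification. The equation then bounds $|U_t|$. So let $H$ and $g$ be smooth, and put
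\[
\ell(R)=\min\{1,(40\,C_2K_R)^{-1/\sigma}\}.
\]
We show that a bound $R/2$ at time $t_1$ gives the bound $R$ on $[t_1-\ell(R),t_1]$. Since $\ell(R)\geq c/\log R$, we have $\sum_k\ell(2^kR_0)=\infty$. Hence a number of such steps that does not depend on the mollification covers $[0,T]$.

\textbf{Case 1.} Let $\mu+\theta/2>1$. For $\eta>0$ let $U$ be the classical solution of
\[
-U_t+H(t,x,-U_x)=\eta\Delta U,\qquad U(T,\cdot)=g.
\]
It has bounded derivatives and converges to the viscosity solution as $\eta\to0$ \cite{CL}. The function $t\mapsto\|U_x(t,\cdot)\|_\infty$ is continuous. It therefore suffices to prove the following for small $\eta$: if $|U_x|\leq R$ on $[t_0,t_1]$, $|U_x(t_1,\cdot)|\leq R/2$ and $t_1-t_0\leq\ell(R)$, then $|U_x(t_0,x_0)|\leq3R/4$ for every $x_0$.

Let $\mathcal W$ be an auxiliary Brownian motion, and let
\[
dX=H_p(t,X,P)\,dt+\sqrt{2\eta}\,d\mathcal W,\qquad X_{t_0}=x_0,\qquad P_t=-U_x(t,X_t).
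\]
Differentiating the equation in $x$ and applying It\^o's formula, we get $dP=-H_x(t,X,P)\,dt+dM$. Here $M$ is a square integrable martingale with $M_{t_0}=0$. The process $Y_t=X_t-\sqrt{2\eta}(\mathcal W_t-\mathcal W_{t_0})$ is $C_1$-Lipschitz. With $I$ as in Lemma \ref{lem-sew},
\[
P_t-P_{t_0}=-I_t-F_t+M_t,\qquad F_t=\int_{t_0}^t\big(H_x(s,X,P)-H_x(s,Y,P)\big)\,ds.
\]
Since $H$ is smooth, $[F]_2\leq R/8$ when $\eta$ is small, uniformly in $t_0,t_1,x_0$. The increments of $M$ are orthogonal, so
\[
[M]_2=\|M_{t_1}\|_2\leq2R+[I]_2+[F]_2.
\]
Thus $[P]_2\leq3R+2[I]_2$. Lemma \ref{lem-sew} with $\nu=2$ gives $[I]_2\leq(4R+2[I]_2)/40$. As $[I]_2$ is finite, $[I]_2\leq R/8$. Taking expectations, we obtain
\[
|U_x(t_0,x_0)|=|\E(P_{t_1}+I_{t_1}+F_{t_1})|\leq R/2+R/8+R/8.
\]

\textbf{Case 2.} Let $H$ be convex and $\mu+\theta\alpha>1$. Add $\eta|p|^2/2$ to $H$. The Lagrangian becomes smooth and uniformly convex with quadratic growth, and the value function is a locally Lipschitz solution. At its points of differentiability, $-U_x(t_0,x_0)=P_{t_0}$ for some solution of
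\[
\dot X=H_p(t,X,P)+\eta P,\qquad\dot P=-H_x(t,X,P),\qquad P_T=-g_x(X_T);
\]
see \cite[Chap.~6]{CS}. We bound $P$ along each such solution. On an interval $[s,t_1]$ of length at most $\ell(R)$ where $|P|\leq R$, the path $X$ is $C_1$-Lipschitz if $\eta R\leq1$. Apply Lemma \ref{lem-sew} with $Y=X$ and $\nu=1/\alpha$. Now $[I]_\nu=[P]_\nu$, so $|P_s-P_{t_1}|\leq R/39$. By continuity, $|P_{t_1}|\leq R/2$ implies $|P|\leq R$ on $[t_1-\ell(R),t_1]$. Finally let $\eta\to0$.

The concave case follows by replacing $U$ with $-U$.
\end{proof}

\section{The comparison principle and the value function}\label{sec-cmp}

\noindent In this section we prove Theorem \ref{thm-det}. Put $\psi(t,x)=e^{-2C_0t}\sqrt{1+|x|^2}$ and $\Omega_a=\{\psi<a\}\subset[0,T]\times\R^n$. Note that
\begin{equation}\label{cone}
\psi_t+C_0(1+|x|)|\psi_x|\leq0.
\end{equation}
The next lemma is classical. We include the proof because it shows that no regularity in $x$ is used.

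\begin{Lem}\label{lem-loc}
Assume \textup{(A1)} and \textup{(A2)}. Let $U$ be a subsolution and $W$ a supersolution in $\Omega_a$, one of them locally Lipschitz. If $U\leq W$ on $\Omega_a\cap\{t=T\}$, then $U\leq W$ in $\Omega_a$.
\end{Lem}

\begin{proof}
By symmetry let $U$ be locally Lipschitz. Suppose that $U>W$ at $(t_0,x_0)$. Take $b$ with $\psi(t_0,x_0)<b<a$, and consider the compact set $\mathcal K=\{\psi\leq b\}$. Choose a smooth nondecreasing $\Phi\geq0$ with $\Phi(\psi(t_0,x_0))=0$ and $\Phi(b)>\max_{\mathcal K}(U-W)$. Put $\tilde U=U-\Phi(\psi)-\delta(T-t)$. By \eqref{cone}, its supergradients satisfy $-p_t+H(t,x,-p_x)\leq-\delta$. For small $\delta>0$ the maximum of $\tilde U-W$ over $\mathcal K$ is positive, and it is attained only where $\psi<b$ and $t<T$.

Maximize $\tilde U(t,x)-W(s,y)-|(t-s,x-y)|^2/(2\varepsilon)$ over $\mathcal K\times\mathcal K$. As $\varepsilon\to0$, the maximizers accumulate only at maximum points of $\tilde U-W$. The vector $p=(x-y)/\varepsilon$ stays bounded, because $\tilde U$ is Lipschitz. Subtracting the two inequalities gives $H(s,y,-p)-H(t,x,-p)\geq\delta$. This contradicts (A1).
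\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-det}]
\textbf{Step 1.} Let $g$ be locally Lipschitz, and let $\chi\geq0$ be a smooth compactly supported function of $x$ that equals $1$ on $\Omega_a$. On bounded sets of $x$ and for $|p|\leq R$, the integral $\int_s^tH\,d\tau$ is bounded by $CR(t-s)$. Its Lipschitz constant is at most $K_RR(t-s)^\alpha$ in $x$ and at most $C(t-s)$ in $p$. By the product rule, $\chi H$ satisfies \eqref{ALC}. Proposition \ref{prop-lip}, applied to $\chi H$ and $\chi g$, gives a Lipschitz solution of \eqref{HJ} in $\Omega_a$. By Lemma \ref{lem-loc} these solutions agree for different $a$. So \eqref{HJ} has a locally Lipschitz solution.

\textbf{Step 2.} Let $U,W$ be as in (i), and let $\delta>0$. Near each point, some real constant lies between $U(T,\cdot)-\delta$ and $W(T,\cdot)+\delta$. A partition of unity gives a smooth $g$ between these functions. If $Z$ is the solution from Step 1, then $U-\delta\leq Z\leq W+\delta$ by Lemma \ref{lem-loc}. This proves (i). Part (ii) follows by approximating $g$ uniformly by smooth functions.

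\textbf{Step 3.} Let $H$ be convex and $g$ lsc. Choose locally Lipschitz $g_k\nearrow g$, and let $U_k$ be the corresponding solutions. Interior subgradients of $U_k$ lie in the convex hull of limits of its gradients. By convexity of $H$, they satisfy the reverse of \eqref{super}. This extends to $t=T$ by (E) with time reversed. So each $U_k$ is an lsc solution, and by stability so is the increasing limit $\sup_kU_k$. It remains to show that every lsc solution $U$ equals $V$.

\textbf{Step 4.} We prove $U\leq V$. Let $x(\cdot)$ be an arc of finite action starting at $(t_0,x_0)$, with $t_0<T$. It is Lipschitz by (A2). For a real $c\leq U(t_0,x_0)$ put
\[
Z(t,x(t))=c-\int_{t_0}^tL(s,x(s),\dot x(s))\,ds,
\]
and let $Z=-\infty$ off the arc. Let $(p_t,p_x)$ be a supergradient of $Z$ at $(t,x(t))$ with $t>t_0$. Compare with $(s,x(s))$ as $s\nearrow t$, using $L\geq-\langle\dot x,p_x\rangle-H(s,x,-p_x)$. This gives $p_t-H(t,x(t),-p_x)\leq0$. The subgradients of $U$ satisfy the opposite inequality for $t_0<t\leq T$.

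After time reversal, $Z$ is thus a subsolution and $U$ a supersolution for the concave Hamiltonian $-H(T-t,x,p)$, which satisfies \eqref{ALC}. By (i), $Z(T,x(T))\leq g(x(T))$. Hence $U\leq V$.

\textbf{Step 5.} We prove $V\leq U$. Let $V_k$ be the value function for $g_k$, and let $\varphi\in C^1$ have bounded gradient. The inclusion $\dot x\in\partial_pH(t,x,-\varphi_x(t,x))$ is upper semicontinuous, with nonempty compact convex values and linear growth. It therefore has a solution from every initial point \cite[Chap.~2]{AC}. Along this solution $L=-\langle\dot x,\varphi_x\rangle-H(t,x,-\varphi_x)$, so for $s<t$
\[
(V_k-\varphi)(s,x(s))\leq(V_k-\varphi)(t,x(t))+\int_s^t\big(\varphi_t-H(\tau,x,-\varphi_x)\big)\,d\tau.
\]
Taking $\varphi=0$ shows that $V_k$ is locally bounded above and $V_k^*(T,\cdot)\leq g_k$. Now take initial points that approach a local maximum of $V_k^*-\varphi$ and realize the upper limit. This shows that $V_k^*$ is a subsolution. Hence $V_k\leq U$ by (i). Arcs of finite action from a given point are equi-Lipschitz, and the action is lower semicontinuous along their uniform limits \cite{Io}. Therefore $V=\sup_kV_k\leq U$.
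\end{proof}

\section{Regularity of the averaged Hamiltonian}\label{sec-av}

\noindent In this section we prove Proposition \ref{prop-av}. Let $\Delta_j$, $j\geq0$, be the Littlewood-Paley blocks in $x$ \cite{BCD}.

\begin{Lem}\label{lem-av}
Let $f(t,x)$ be continuous with $|f|\leq A$, and let each $f(t,\cdot)$ have its spectrum in that of $\Delta_j$. Then for $0\leq a\leq\frac1{2h}$ and $m<\infty$,
\[
\Big\|\int_s^tf(\tau,B_\tau)\,d\tau\Big\|_m\leq C_mA\,2^{-ja}(t-s)^{1-ah}.
\]
\end{Lem}

\begin{proof}
Put $\ell=2^{-j/h}$. The claim is trivial if $j=0$ or $t-s\leq\ell$, so assume otherwise. Let $(\mathcal F_u)$ be the filtration of the Mandelbrot-Van Ness representation of $B$. Given $\mathcal F_u$, the variable $B_\tau$ is Gaussian with covariance $c(\tau-u)^{2h}\mathrm{Id}$. By \cite[Lem.~2.4]{BCD},
\[
|\E[f(\tau,B_\tau)\mid\mathcal F_u]|\leq CA\exp\big(-c\,4^j(\tau-u)^{2h}\big),
\]
and the integral of the right side over $\tau>u$ is at most $CA\ell$. Condition $\int_s^tf\,d\tau$ on $\mathcal F_{\min\{s+i\ell,t\}}$ for $i=0,1,\dots$. This gives a martingale whose initial value and increments are bounded by $CA\ell$. Azuma's inequality yields the bound $C_mA\sqrt{\ell(t-s)}$, which is at most $C_mA\,\ell^{ah}(t-s)^{1-ah}$.
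\end{proof}

\begin{Lem}\label{lem-chain}
Let $Z$ be a continuous random field on a compact set in $\R^d$. Suppose that $\|Z_u-Z_v\|_m\leq C_m|u-v|^c$ for some $c>0$ and all $m$. For $\varepsilon\in\,]0,1[$ and $m>2d/(c\varepsilon)$ there is a random variable $\Gamma$ such that
\[
|Z_u-Z_v|\leq\Gamma\,\|Z_u-Z_v\|_m^{1-\varepsilon}\quad\text{for all }u,v,
\]
and $\|\Gamma\|_m$ is bounded in terms of the set, $c$, $\varepsilon$, $m$ and $C_m$.
\end{Lem}

\begin{proof}
After scaling, assume $\|Z_u-Z_v\|_m\leq1$. Take nets $\mathcal N_i$ with at most $C2^{id/c}$ points, such that each $u$ has some $u_i\in\mathcal N_i$ with $C_m|u-u_i|^c\leq2^{-i}$. Let $Y_i$ be the maximum of $|Z_u-Z_v|$ over those $u,v\in\mathcal N_i\cup\mathcal N_{i+1}$ for which $\|Z_u-Z_v\|_m\leq3\cdot2^{-i}$. Then $\|Y_i\|_m\leq C2^{-i+2id/(cm)}$. For arbitrary $u,v$ with $\|Z_u-Z_v\|_m\leq2^{-i}$, telescoping gives $|Z_u-Z_v|\leq3\sum_{l\geq i}Y_l$. So $\Gamma=6\sum_l2^{l(1-\varepsilon)}Y_l$ has the required properties.
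\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-av}]
The paths of $B$ are bounded. Using countably many cutoffs, we may assume that $H$ vanishes for large $|x|$. For $R=2^k$, $k\geq1$, and $|p|\leq1$ put
\[
f_j(t,x,p)=R^{-1}D_x\Delta_jH(t,x,Rp).
\]
By (A3) and Bernstein's inequality,
\[
|f_j|\leq C2^{j(1-\gamma)},\qquad|f_j(t,x,p)-f_j(t,y,p)|\leq C2^{j(3/2-\gamma)}|x-y|^{1/2}.
\]
Since $\gamma>\gamma_h$, we can choose $a$ with $\frac32-\gamma<a<\frac1{2h}$. Put $\alpha_0=1-ah>1/2$. For increments in $p$ we distinguish two cases.

\textbf{Case 1.} Assume (c), or (a) with $\kappa=0$. Then
\[
|f_j(t,x,p)-f_j(t,x,q)|\leq C2^{j(1-\kappa)}|p-q|.
\]
Choose $a'$ with $1-\kappa<a'<\frac1{2h}$, and put $\mu_0=1-a'h$ and $\theta_0=1$. Then $\mu_0+\theta_0/2>1$.

\textbf{Case 2.} Assume (b). Choose $\theta_0<1$ with $\theta_0\alpha_0>1/2$. By (A2) and (A3),
\[
|f_j(t,x,p)-f_j(t,x,q)|\leq C2^j\min\{|p-q|,2^{-j\gamma}\}\leq C2^{j(1-(1-\theta_0)\gamma)}|p-q|^{\theta_0}.
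\]
Put $a'=1$ and $\mu_0=1/2$. Then $\mu_0+\theta_0\alpha_0>1$.

In both cases apply Lemma \ref{lem-av} with $a$ and with $a'$. For some $\varepsilon_0>0$, the field
\[
Z(s,t,x,p)=2^{j\varepsilon_0}\int_s^tf_j(\tau,x+B_\tau,p)\,d\tau
\]
satisfies, uniformly in $j$ and $k$,
\begin{align*}
\|Z(s,t,x,p)\|_m&\leq C_m(t-s)^{\alpha_0},\\
\|Z(s,t,x,p)-Z(s,t,y,q)\|_m&\leq C_m\big[(t-s)^{\alpha_0}|x-y|^{1/2}+(t-s)^{\mu_0}|p-q|^{\theta_0}\big].
\end{align*}
Since $Z$ is additive in the time interval, Lemma \ref{lem-chain} applies on $\{s\leq t,\ |x|\leq r,\ |p|\leq1\}$. The same two bounds then hold pathwise, with a random constant $\Gamma_{j,k}$ and with all exponents multiplied by $1-\varepsilon$. For small $\varepsilon$ the new exponents are still admissible in \eqref{ALC}.

The variables $\Gamma_k=\sum_j2^{-j\varepsilon_0}\Gamma_{j,k}$ are bounded in $L^m$. Thus the Littlewood-Paley series of $\int_s^tH^Bd\tau$ can be differentiated term by term in $x$, and \eqref{ALC} holds for $R=2^k$ with $C\Gamma_k$ in place of $K_R$. Take $m>1/\sigma$. Then $\E\sum_k(\Gamma_kk^{-\sigma})^m<\infty$, so $\Gamma_k=O(k^\sigma)$ almost surely.
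\end{proof}

\section{Example of Hamiltonian}\label{sec-ex}

\noindent In this section we construct a Hamiltonian, acting for a short time, that rounds the positions of parallel hyperplanes to a grid. In the next section we repeat it on finer and finer grids. The notation of Sections \ref{sec-lip}--\ref{sec-av} is no longer in force.

Decreasing $h$ slightly, we may assume in Theorem \ref{thm-neg} that $B$ is $h$-H\"older. Throughout this section $B$ is a \emph{fixed} path with $h$-H\"older constant at most $M$. The Hamiltonian is random, with a law that does not depend on $B$, and all probabilities refer to its coefficients.

Fix an integer $D\geq14/(\gamma_h-\gamma)$, so that $D\geq14$. Put $m=6D+2$ and $n=m+2$, and write $x=(z,y,w_1,\dots,w_m)$. For a small $\rho$ of the form $2^{-k}$ put
\begin{equation}\label{par}
\delta=\rho^D,\qquad Q=\rho^{-3},\qquad N=\rho^4/\delta,\qquad a=\delta^2\rho^{-12},\qquad\lambda=2\pi\delta^2/N.
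\end{equation}
The numbers $1/\delta$, $Q$ and $N$ are integers. Constants $c,C>0$ do not depend on $\rho$, and $\rho$ is always small enough in terms of $D$, $h$ and $M$.

\subsection{Elementary operations}
We build $H$ from \emph{operations}, each of which occupies a time interval. Since \eqref{HJ} is solved backwards, each operation is placed in time immediately before the preceding one. Each is continuous, vanishes at the ends of its interval, has bounded derivatives in $x$ for bounded $p$, and satisfies
\begin{equation}\label{odd}
H(t,x,sp)=sH(t,x,p)\quad\text{for all }s\in\R.
\end{equation}
For finitely many operations, $H^B$ satisfies \eqref{ALC} with all exponents equal to $1$. We denote the solution operator on continuous functions by $S$.

By \eqref{odd}, a continuous monotone function of a solution is a solution \cite{BSS}. For a closed set $E=\{\Phi\leq0\}$ with $\Phi$ continuous, put $S(E)=\{S\Phi\leq0\}$. This set does not depend on $\Phi$, and it increases with $E$. Indeed, if $\{\Phi\leq0\}\subset\{\Phi'\leq0\}$, then on any compact set $\Phi'\leq\vartheta(\Phi)$ for some continuous nondecreasing $\vartheta$ with $\vartheta(0)=0$, and the speed of propagation is finite.

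\emph{Extrema along a segment.} Let $e$ be a unit vector with $|e_z|\leq1/4$, and let $l>0$. On an interval of length $l\rho^{-1/2}$ put
\[
H_0(t,p)=\pm\chi(t)\max\big\{-|\langle e,p\rangle|,\min\{p_z,|\langle e,p\rangle|\}\big\},
\]
where $0\leq\chi\leq2\rho^{1/2}$ and $\int\chi=l$. Suppose that $\Phi=z+\Psi$ with $\Lip\Psi\leq1/4$. Then, depending on the sign,
\begin{equation}\label{ext}
S\Phi(x)=\min_{|s|\leq l}\Phi(x+se)\qquad\text{or}\qquad S\Phi(x)=\max_{|s|\leq l}\Phi(x+se).
\end{equation}
Indeed, these formulas solve the equations with Hamiltonians $\pm\chi|\langle e,p\rangle|$. They preserve the form of $\Phi$, so all sub- and supergradients satisfy $p_z\geq|\langle e,p\rangle|$.

\emph{Waves.} Let $e\perp k$ be vectors with $|e|\leq C$ and $|k|\leq C/r$. A wave of size $A$ and duration $\tau$ is defined as follows. Put $\Delta=\rho r^{1/h}$ and $J=\lfloor\tau/\Delta\rfloor$. Take functions $0\leq\chi_j\leq2/\Delta$ of integral $1$, supported in $J$ consecutive intervals of length $\Delta$. Let $\xi_j$ be independent and uniformly distributed in the unit disc of $\mathbb C$. The Hamiltonian is $\langle b,p\rangle$, with the divergence free field
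\[
b(t,x)=AJ^{-1/2}\sum_{j=1}^J\chi_j(t)\re\big(\xi_je^{\ii\langle k,x\rangle}\big)\,e.
\]
We use two kinds of waves. The first kind has $r=\tau=\delta$ and $A\leq a$. The second kind has $r=\delta^2$, $\tau=\rho$ and $A=\lambda\rho^{-4}$. For both kinds $J\geq4$, and \eqref{par} gives
\begin{equation}\label{holder}
\|b(t,\cdot)\|_{C^\gamma}\leq CA(\tau\Delta)^{-1/2}r^{-\gamma}\leq Cr^{\gamma_h-\gamma}\rho^{-13}\leq C\rho.
\end{equation}
This is where the assumption $\gamma<\gamma_h$ enters.

The phase $\langle k,x\rangle$ is constant along characteristics. Therefore
\begin{equation}\label{wave}
S\Phi(x)=\Phi\big(x+\re(Ze^{\ii\langle k,x\rangle})\,e\big),\qquad Z=AJ^{-1/2}\sum_j\xi_j\int\chi_j(t)e^{\ii\langle k,B_t\rangle}dt.
\end{equation}
On an interval of length $\Delta$ the function $\langle k,B_t\rangle$ varies by at most $CM\rho^h\leq1$. So the integrals in \eqref{wave} have moduli in $[1/2,1]$. The characteristic function of $\xi_j$ is bounded by $(1+c|s|^2)^{-1/2}$. Since $J\geq4$, that of $Z/A$ is bounded by $(1+c|s|^2)^{-2}$. Fourier inversion and Hoeffding's inequality now give
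\begin{equation}\label{law}
Z\text{ has a density at most }CA^{-2},\qquad\mathbb P(|Z|>A/\rho)\leq4e^{-c/\rho^2}.
\end{equation}
Different waves use independent coefficients.

\subsection{Transfer of a phase}
The main step is to translate a small periodic profile by an amount that depends linearly on $x$, with almost no change in its shape. We begin with an auxiliary fact.

\begin{Lem}\label{lem-iso}
Let $P$ and $v$ be continuous functions on a compact set, with $|v|\leq1$, and let $d>0$. Call $s\in\R$ bad if $v$ has oscillation greater than $d$ on the set $\{P+sv\leq\min(P+sv)+\lambda\}$. The bad numbers form a set of measure at most $16\lambda/d^2$.
\end{Lem}

\begin{proof}
The function $F(s)=\min(P+sv)$ is concave and $1$-Lipschitz. Put $l=4\lambda/d$. The function $2F(s)-F(s+l)-F(s-l)$ is nonnegative, and its integral is at most $2l^2$. At a bad $s$ it is at least $ld-2\lambda=2\lambda$.
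\end{proof}

Let $\mathcal F$ be the set of $2\pi\delta^2$-periodic functions $f:\R\to\R$ with $\osc f\leq\lambda$ and $\Lip f\leq2\pi\delta\rho^{-10}$.

\begin{Lem}\label{lem-transfer}
Let $(\eta,\omega)$ be one of the pairs of linear forms $(y,\,w_1+z)$ and $(y+w_1,\,-w_1)$. There is a sequence of operations, of total duration at most $C\delta\rho^{-7/2}$, with the following property. With probability at least $1-C\delta\rho^{-2}$ there are numbers $c_1,c_2$ such that
\[
\big|S[z+f(\eta)]-\big(z+c_1+f(\eta+\omega+c_2)\big)\big|\leq\delta^6\quad\text{for all }f\in\mathcal F.
\]
\end{Lem}

The idea is to add a periodic potential in $\omega$ with a corner at its minimum, and then to minimize along the lines $\eta+\omega=\mathrm{const}$. The corner fixes the minimizer regardless of $f$. A single wave is too often too weak for this, so a second variable is used to select a place where the potential is strong. That variable has to be fixed in turn. Each further variable reduces the remaining uncertainty by a factor $C\rho$, and this is why the dimension is large.

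\begin{proof}
We use the linear coordinates $z$, $\eta$, $\varphi_1=\omega/\delta$ and $\varphi_j=w_j/\delta$ for $2\leq j\leq m$. All waves are of the first kind. Their phases are linear combinations of the $\varphi_j$, and $e=\partial/\partial z$ in these coordinates. By \eqref{wave}, such a wave simply adds $\re(Ze^{\ii\langle k,x\rangle})$ to any function $z+F(\eta,\varphi)$.

\textbf{Step 1.} We describe the operations. For $j=m-1,m-2,\dots,1$, in this order, do the following. Apply $D$ waves of size $a$ with phases $\varphi_j+l\varphi_{j+1}/Q$, where $0\leq l<D$. Together they add
\[
\re\big(Z_j(\varphi_{j+1})e^{\ii\varphi_j}\big)=-|Z_j(\varphi_{j+1})|\cos\big(\varphi_j-\theta_j(\varphi_{j+1})\big),\qquad Z_j(s)=\sum_lZ_{j,l}e^{\ii ls/Q}.
\]
Then take the maximum over shifts of $\varphi_j$ by at most $\pi/4$. The earlier terms do not depend on $\varphi_j$. So only the new term changes, and it becomes $|Z_j(\varphi_{j+1})|\,\mathsf k(s_j)$, where
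\[
s_j=\dist\big(\varphi_j,\theta_j(\varphi_{j+1})+2\pi\Z\big),\qquad\mathsf k(s)=-\cos\min\{s+\pi/4,\pi\}.
\]
Note that $\mathsf k(0)=-1/\sqrt2$ and $\mathsf k(s)-\mathsf k(0)\geq cs$ on $[0,\pi]$.

Next, for $2\leq j\leq m$, apply a wave of size $a\rho^3$ with phase $\varphi_j/Q$. We have now obtained $z+f(\eta)+P(\varphi)$, where
\[
P(\varphi)=\sum_{j=1}^{m-1}|Z_j(\varphi_{j+1})|\,\mathsf k(s_j)+\sum_{j=2}^m\re\big(Y_je^{\ii\varphi_j/Q}\big).
\]
The function $P$ has period $2\pi$ in $\varphi_1$ and period $2\pi Q$ in the other variables. Finally, take the minimum over a period in each $\varphi_j$, $j\geq2$, and over a period in $\varphi_1$ with $z$ and $\eta+\omega$ fixed. The result is
\begin{equation}\label{result}
z+\min_{\varphi}\{P(\varphi)+G(\varphi_1)\},\qquad G(s)=f(\eta+\omega-\delta s).
\end{equation}
The function $G$ is $2\pi$-periodic, with $\osc G\leq\lambda\leq a\rho^2$ and $\Lip G\leq2\pi a\rho^2$. The number of operations is bounded and each segment has length at most $CQ\delta$. This gives the stated duration.

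\textbf{Step 2.} We describe the good event. By \eqref{law}, with probability at least $1-C\delta$,
\begin{equation}\label{good}
|Z_{j,l}|\leq a/\rho,\qquad|Y_j|\leq a\rho^2,\qquad\max_l|Z_{j,l}|\geq a\rho\qquad\text{for all }j,l.
\end{equation}
Here the last condition fails with probability at most $m(C\rho^2)^D$. On this event all functions in Step 1 differ from $z$ by a function with Lipschitz constant at most $C\delta\rho^{-13}\leq C\rho$ in $x$. So the use of \eqref{ext} is justified. Moreover,
\begin{equation}\label{Zj}
\Lip Z_j\leq Ca\rho^2,\qquad A_j:=\max|Z_j|\geq a\rho.
\end{equation}

Let $\mathcal M=\{P\leq\min P+\lambda\}$. We also require that
\begin{equation}\label{iso}
\dist(\varphi_j-\varphi_j',2\pi Q\Z)\leq1\quad\text{for all }\varphi,\varphi'\in\mathcal M\text{ and }j\geq2.
\end{equation}
If this fails for some $j$, then $\cos(\varphi_j/Q)$ or $\sin(\varphi_j/Q)$ oscillates on $\mathcal M$ by more than $c\rho^3$. Condition on all waves except the one that produces $Y_j$, and apply Lemma \ref{lem-iso} to the real and imaginary parts of $Y_j$. The offending values in the disc $|Y_j|\leq a\rho^2$ have area at most $Ca\rho^2\lambda\rho^{-6}$. By \eqref{law}, their probability is at most
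\[
C(a\rho^3)^{-2}a\rho^2\lambda\rho^{-6}\leq C\delta\rho^{-2}.
\]
From now on we assume \eqref{good} and \eqref{iso}.

\textbf{Step 3.} We show that the waves are strong on $\mathcal M$. Call $\varphi$ \emph{pinned} if $s_j=0$ for all $j<m$. Choosing $\varphi_m,\varphi_{m-1},\dots,\varphi_1$ in turn, we find a pinned point at which each $\varphi_{j+1}$ is within $\pi$ of a maximum point of $|Z_j|$. By \eqref{Zj},
\[
\min P\leq-\tfrac1{\sqrt2}\sum_jA_j+Ca\rho^2.
\]
On the other hand, $P(\varphi)\geq-\frac1{\sqrt2}\sum_j|Z_j(\varphi_{j+1})|-Ca\rho^2$ everywhere. So for $\varphi\in\mathcal M$ and every $j<m$ we have $|Z_j(\varphi_{j+1})|\geq A_j-Ca\rho^2$. Consequently, on $[\varphi_{j+1}-\pi,\varphi_{j+1}+\pi]$,
\begin{equation}\label{branch}
|Z_j|\geq a\rho/2,\quad\text{and }\theta_j\text{ has a branch with Lipschitz constant at most }C\rho.
\end{equation}

\textbf{Step 4.} We show that minimizers are pinned. Given $\varphi\in\mathcal M$, put $\varphi_m'=\varphi_m$. For $j=m-1,\dots,1$, let $\varphi_j'$ be a point of $\theta_j(\varphi'_{j+1})+2\pi\Z$ nearest to $\varphi_j$. Then $\varphi'$ is pinned and $r_j=|\varphi_j-\varphi_j'|\leq\pi$. By \eqref{branch}, $r_j\leq s_j+C\rho\,r_{j+1}$, and hence $\sum r_j\leq2\sum s_j$. Using \eqref{good}, \eqref{Zj} and \eqref{branch}, we get
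\[
P(\varphi)-P(\varphi')\geq c\,a\rho\sum_js_j-Ca\rho^2\sum_jr_j\geq c'a\rho\sum_jr_j.
\]
Since $\osc G\leq\lambda$, every minimizer of $P+G$ lies in $\mathcal M$. Since $\Lip G<c'a\rho$, the last inequality shows that it is pinned. In particular this holds for $G=0$.

\textbf{Step 5.} Fix a minimizer $\varphi^*$ of $P$, and let $\varphi$ minimize $P+G$. By \eqref{iso} and periodicity we may assume that $|\varphi_j-\varphi_j^*|\leq1$ for $j\geq2$. Both points are pinned, so \eqref{branch} gives
\[
\dist(\varphi_j-\varphi_j^*,2\pi\Z)\leq C\rho\,|\varphi_{j+1}-\varphi_{j+1}^*|\quad\text{for }j<m.
\]
For $j\geq2$ the left side equals $|\varphi_j-\varphi_j^*|$. Therefore $\dist(\varphi_1-\varphi_1^*,2\pi\Z)\leq(C\rho)^{m-1}\leq\delta^6$. As $\Lip G\leq1$, the minimum in \eqref{result} is within $\delta^6$ of $\min P+G(\varphi_1^*)$. This is the claim, with $c_1=\min P$ and $c_2=-\delta\varphi_1^*$.
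\end{proof}

\subsection{Rounding}
We now apply Lemma \ref{lem-transfer} $2N$ times to shear a sawtooth.

\begin{Prop}\label{prop-round}
There is a sequence of operations, of total duration at most $C\rho^{1/2}$, with the following property. Let $0\leq u'-u\leq\rho^{1/2}\lambda$. With probability at least $1-C\rho^{1/2}$ there is a number $v$ such that
\[
\{z\leq v\}\subset S(\{z\leq u\})\subset S(\{z\leq u'\})\subset\{z\leq v+3\rho\lambda\}.
\]
\end{Prop}

\begin{proof}
Put $\ell=\delta^2$ and $\nu=(1-\rho)/N$. We follow all the half-spaces $\{z\leq s\}$ at once. The first operation lasts time $\rho$ and has a field $b$ that does not depend on $x$. It replaces $s$ with $s+\zeta$, where $\zeta$ is uniform on $[0,\lambda]$ and independent of everything else. The random translations below depend neither on $s$ nor on $\zeta$.

We use two waves of the second kind, both with phase $y/\ell$ and with $e$ the direction of the $z$-axis. Up to translations in $y$ and $z$, they replace $z$ with $z+f_0(y)$ and $z+f_1(y)$ respectively, where $f_i(y)=\alpha_i(1-\cos(y/\ell))$. By \eqref{law}, with probability at least $1-C\rho^2$ both $\alpha_i$ lie in $[\lambda\rho^{-3},\lambda\rho^{-5}]$. We assume this. Then
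\begin{equation}\label{fi}
\Lip f_i\leq2\pi\delta\rho^{-9},\qquad f_i(y)\geq\lambda\quad\text{if }\dist(y,2\pi\ell\Z)\geq\rho\ell.
\end{equation}

\textbf{Step 1.} Apply the first wave. Then take the minimum along a segment parallel to $(z,y)=(\nu,1)$ whose $y$-projection has length $2\pi\ell$. Up to a translation, the half-space becomes
\[
E=\{z+f(y)\leq s+\zeta\},\qquad f(y)=\min_{t\geq0}\{f_0(y+t)+\nu t\}.
\]
The function $f$ is $2\pi\ell$-periodic and satisfies
\[
f(0)=0,\qquad0\leq f\leq\lambda,\qquad-\nu\leq f'\leq2\pi\delta\rho^{-9}.
\]
If $y\in[\rho\ell,3\rho\ell]$, then for each $t\geq0$ either $f_0(y+t)\geq\lambda$ or $t\geq(2\pi-4\rho)\ell$. Hence
\begin{equation}\label{tooth}
f\geq(1-2\rho)\lambda\quad\text{on }[\rho\ell,3\rho\ell].
\end{equation}

\textbf{Step 2.} Let $\Sigma(z,y,w)=(z,y-z,w)$, so that $\Sigma^iE=\{z+f(y+iz)\leq s+\zeta\}$. For $0\leq i\leq N$ we have $1+if'\geq\rho$. So $\Sigma^iE$ is the subgraph of a periodic function of $y$, with oscillation at most $\lambda$ and slope at most $\Lip f/\rho$. That is, $\Sigma^iE$ and all its translates have the form $\{z+\tilde f(y)\leq0\}$ with $\tilde f\in\mathcal F$.

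Apply Lemma \ref{lem-transfer} with the first pair and then with the second pair. Consider a translate $E'=\{z+\tilde f(y)\leq0\}$ of $\Sigma^iE$, where $i<N$. The first application sends $E'$ to a set lying between the two sets
\[
\{z+c_1+\tilde f(y+w_1+z+c_2)\leq\pm\delta^6\}.
\]
These are translates of $\Sigma E'$ with $y+w_1$ in place of $y$. So they have the form $\{z+\hat f(y+w_1)\leq0\}$ with $\hat f\in\mathcal F$. The second application turns $y+w_1$ back into $y$. Thus the image of $E'$ lies between two translates of $\Sigma E'+X$ by vectors of length at most $C\delta^6$. The vector $X$ does not depend on $E'$.

Repeat this $N$ times, with independent coefficients. The duration is at most $CN\delta\rho^{-7/2}=C\rho^{1/2}$. The probability of failure is at most $CN\delta\rho^{-2}=C\rho^2$. Each error vector is sheared at most $N$ times, so the accumulated error is at most $CN^2\delta^6\leq C\delta^4$. Since the slopes are less than $1$, the error vectors may be taken parallel to the $z$-axis, and of length at most $\rho\lambda$. Up to this error and a translation, our set is now
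\[
\{\Phi\leq s+\zeta\},\qquad\Phi(z,y)=z+f(y+Nz).
\]

\textbf{Step 3.} Apply the second wave, and take the minimum over a period in $y$. These operations commute with translations in $z$. Formula \eqref{ext} applies when the set is written as a subgraph, and it gives the union of all translates in $y$. Since $\Phi(z,y+t)=\Phi(z+t/N,y)-t/N$, the random shifts in $y$ can be absorbed into constants. So, up to an error $\rho\lambda$ in $z$, the final set is
\[
\{\psi(z-z_0)\leq s+\zeta-s_0\},\qquad\psi(z)=\min_y\Phi(z+f_1(y),y),
\]
where $z_0$ and $s_0$ depend neither on $s$ nor on $\zeta$.

The function $\psi$ is nondecreasing, $\psi(z+\lambda)=\psi(z)+\lambda$, and $\psi(0)\leq\Phi(0,0)=0$. We claim that $\psi(z_1)\geq(1-2\rho)\lambda$ for $z_1=2\rho\ell/N\leq\rho\lambda$. If $\dist(y,2\pi\ell\Z)\geq\rho\ell$, then $\Phi(z_1+f_1(y),y)\geq f_1(y)\geq\lambda$ by \eqref{fi}. If $|y|\leq\rho\ell$, then \eqref{tooth} gives
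\[
\Phi(z_1+f_1(y),y)\geq\Phi(z_1,y)\geq f(y+2\rho\ell)\geq(1-2\rho)\lambda.
\]
This proves the claim.

Consequently, if $j\in\Z$ and $s+\zeta-s_0\in j\lambda+[0,(1-2\rho)\lambda[$, then $S(\{z\leq s\})$ lies between $\{z\leq v\}$ and $\{z\leq v+3\rho\lambda\}$, where $v=z_0+j\lambda-\rho\lambda$. The shift $\zeta$ is uniform and independent of $s_0$. So $s=u$ and $s=u'$ satisfy this condition with a common $j$, except with probability at most $\rho^{1/2}+2\rho$.
\end{proof}

\section{An example of nonuniqueness}\label{sec-non}

\noindent In this section we prove Theorem \ref{thm-neg}. Choose $M$ so that the $h$-H\"older constant of $B$ is at most $M$ with probability at least $1-\varepsilon/2$.

\subsection{The Hamiltonian}
Let $\rho_k=2^{-k}$, and let $\lambda_k$ be given by \eqref{par}. The ratio $\lambda_{k+1}/\lambda_k$ does not depend on $k$. So for $k_0$ large,
\begin{equation}\label{nest}
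3\rho_k\lambda_k\leq\rho_{k+1}^{1/2}\lambda_{k+1}\quad\text{for }k\geq k_0.
\end{equation}
Put $t_{k_0}=T$. For $k\geq k_0$, place on $[t_{k+1},t_k]$ an independent copy of the operations of Proposition \ref{prop-round} with $\rho=\rho_k$. For large $k_0$ we have $t_k\searrow t_*>0$. On $[0,t_*]$ put
\[
H(t,x,p)=(t_*-t)|p_z|.
\]
On $[t_{k+1},t_k]$ we have $\|b(t,\cdot)\|_{C^\gamma}\leq C\rho_k$ by \eqref{holder}, and the Lipschitz constant of $H_0$ in $p$ is at most $2\rho_k^{1/2}$. So every realization of $H$ is continuous and satisfies (i) and (ii) of Theorem \ref{thm-neg}. For $t\geq t_*$ the speed of propagation is at most $1$.

Let $u$ be the continuous solution on $]t_*,T]\times\R^n$ of the equation with $H^B$ and $u(T,x)=z$. Put $d=\rho_{k_0}^{1/2}\lambda_{k_0}/2$. Fix a path with H\"older constant at most $M$. Apply Proposition \ref{prop-round} successively, starting from the interval $[-d,d]$ and using \eqref{nest}. With probability at least $1-C\rho_{k_0}^{1/2}$ we obtain numbers $v_k\leq v_k'$ with $v_k'-v_k\to0$ such that, for all $k$,
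\begin{equation}\label{jump}
u(t_k,x)\leq-d\quad\text{if }z\leq v_k,\qquad u(t_k,x)\geq d\quad\text{if }z\geq v_k'.
\end{equation}
Take $k_0$ so large that $C\rho_{k_0}^{1/2}<\varepsilon/2$. By Fubini's theorem there is a realization of $H$ for which \eqref{jump} holds with probability at least $1-\varepsilon$ with respect to $B$. We fix this $H$ and a path for which \eqref{jump} holds.

By the finite speed of propagation, for $t_*<t\leq t_k$ we have
\[
u(t,x)\leq-d\quad\text{if }z\leq v_k-(t_k-t_*),\qquad u(t,x)\geq d\quad\text{if }z\geq v_k'+(t_k-t_*).
\]
Hence $v_k$ and $v_k'$ converge to a common limit $z_*$.

\subsection{Two solutions}
Put $g(x)=\min\{|z|,d\}$ and $U=\min\{|u|,d\}$ for $t>t_*$. For $\epsilon>0$ the function $\min\{(|u|-\epsilon)^+,d\}$ is, near each point, a monotone function of $u$. So it is a solution, by \eqref{odd}. Letting $\epsilon\to0$, we see that $U$ is the continuous solution of \eqref{HJ} on $]t_*,T]\times\R^n$.

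We compute its limits at $t=t_*$. Near a point $(t_*,x)$ with $z\neq z_*$ we have $U=d$. At a point with $z=z_*$ the upper limit is $d$. The lower limit there is $0$, because $u(t_k,\cdot)$ vanishes between $z=v_k$ and $z=v_k'$ on every line parallel to the $z$-axis. Any continuous solution of \eqref{HJ} must equal $U$ for $t>t_*$. So there is no continuous solution on $[0,T]\times\R^n$.

Let $U_1=U_2=U$ for $t>t_*$. For $t\leq t_*$ put
\[
U_1(t,x)=d,\qquad U_2(t,x)=\begin{cases}0&\text{if }|z-z_*|\leq(t_*-t)^2/2,\\ d&\text{otherwise.}\end{cases}
\]
For $t<t_*$ both functions satisfy the equation. The first is constant, and the second is a step function of $|z-z_*|-(t_*-t)^2/2$, which is a classical solution away from $z=z_*$. At $t=t_*$ the upper and lower envelopes of both functions equal the upper and lower limits of $U$ from $t>t_*$. By (E), the required inequalities hold there too. Thus $U_1$ and $U_2$ are bounded solutions of \eqref{HJ} with the Hamiltonian $H^B$ and the same Lipschitz terminal condition $g$. They differ on the open set
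\[
\{0<t<t_*,\ |z-z_*|<(t_*-t)^2/2\}.
\]
This completes the proof of Theorem \ref{thm-neg}.\qed

\end{document}
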